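# The ν = 1/2 quantum Hall plateau of bosons in 2D optical lattices with and without a trap

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of the Bose-Hubbard model (BHM) with nearest-neighbour hopping $J$ and a small artificial flux $\alpha$ per plaquette is studied analytically, without band projection or mean-field approximation. For hard-core bosons in the thermodynamic limit, we prove that the filling factor is $\nu=1/2+O(\alpha^2\ln\alpha^{-1})$ on an interval of chemical potential whose width is of order $J\alpha/\ln\alpha^{-1}$. This order is optimal. On the plateau the Středa slope is $1/2+O(\alpha^2\ln^2\alpha)$, and the condensate fraction is $O(\alpha\ln^2\alpha)$. The density estimate extends to finite repulsion. It is also local, and shows that the plateau persists in box potentials, wide Gaussian envelopes and weak harmonic traps.

## I. Introduction

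Laser-assisted tunnelling has made the Harper-Hofstadter Hamiltonian available to cold atoms [1], and a two-atom Laughlin state has been prepared in an optical lattice [2]. These systems are described by the BHM with Peierls phases. Whether a large sample forms a quantum Hall (QH) liquid or a superfluid (SF) depends on small energy differences, which approximate methods find hard to resolve.

Exact diagonalization shows Laughlin features for a few atoms at low flux [3]. Cluster mean-field theories find the QH state to be stable in some cases [4] and metastable in others [5]. Bai *et al.* [6] surveyed $1/5\le\alpha\le1/2$. They obtained QH ground states only at $\alpha=1/4$, and no QH state in a harmonic trap. Tensor-network computations support a $\nu=1/2$ plateau [7], also when the chemical potential varies in space [8]. These lattice results are all numerical. In the continuum, the origin of the plateau is well understood [9]. The reduction to the lowest Landau level (LLL) has been proved at fixed particle number [10], and density bounds are known for Laughlin-type wave functions [11]. Uniform gaps were recently proved for the LLL parent Hamiltonians of fermions [12] and of bosons [13]. For fermions, stability in weak potentials and a uniform energy cost for excess particles are also known [14]. These results, like those for specially designed bands [15], start from a Hamiltonian with exact Laughlin zero modes. The nearest-neighbour BHM has no such structure, and a hard core couples all its bands.

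In this work we prove that the ground state of this model has a $\nu=1/2$ plateau at every sufficiently small flux, with an error that is uniform in the volume and vanishes with $\alpha$. To our knowledge this is the first such proof. We then return to the question of Ref. [6]: which envelope potentials allow the plateau? We find that a small local slope is sufficient, so harmonic traps are included. We do not compute the flux threshold, and we do not prove exact flatness or a spectral gap at fixed $\alpha$.

## II. Theoretical methods

We set $J=1$ and consider bosons on a finite set $\Lambda\subset\mathbb Z^2$ with hard walls. In the symmetric gauge,

$$H=-\sum_{x,\,|e|=1}e^{-i\pi\alpha\,x\wedge e}\,b_x^\dagger b_{x+e}+W-\sum_x(\mu-\varepsilon_x)n_x,\qquad W=\frac U2\sum_xn_x(n_x-1).\tag{1}$$

Here $\varepsilon_x$ is the envelope potential and $x\wedge e=x_1e_2-x_2e_1$. We allow $\sqrt\alpha\le U\le\infty$, where $U=\infty$ is the hard-core case. The relevant scales are

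$$\ell=\alpha^{-1/2},\qquad g=\big(U^{-1}+\ln\alpha^{-1}\big)^{-1},\qquad\Delta=\alpha g.\tag{2}$$

Throughout, $\alpha$ is small, and $c,C$ denote positive constants independent of $\alpha,U,\mu,\Lambda$ and $\varepsilon$.

For $e\in\mathbb R^2$ put $(T_ef)(x)=e^{-i\pi\alpha x\wedge e}f(x+e)$. On $\ell^2(\mathbb Z^2)$ define $h=\sum_{|e|=1}(1-T_e)$, the band bottom $\mu_c=\inf\operatorname{spec}h-4$, and $K=h-4-\mu_c\ge0$. Write $d\Gamma$ for second quantization. In a state $\omega$,

$$\langle H\rangle_\omega=\mathcal E[\omega]-\sum_xm_x\langle n_x\rangle_\omega,\qquad\mathcal E[\omega]=\langle d\Gamma(K)+W\rangle_\omega\ge0,\tag{3}$$

where $m_x=\mu-\mu_c-\varepsilon_x$ is the local chemical potential. We assume $m_x\le\alpha$ on $\Lambda$. We denote by $\psi$ a ground state of $H$ in Fock space, with definite atom number and energy $E_0$.

### A. The lowest band

Let $\mathcal F$ be the space of entire functions with $\|F\|^2=\int|F|^2e^{-|z|^2}dz<\infty$, where $dz=d^2z/\pi$. With $z_x=\sqrt{\pi\alpha}\,(x_1+ix_2)$, the functions $f(x)=\sqrt\alpha F(z_x)e^{-|z_x|^2/2}$ form the continuum LLL in the field $B=2\pi\alpha$. Let $SF$ be the restriction of $f$ to $\mathbb Z^2$.

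For normalized LLL functions $f,f'$ and $|e|,|e'|\le2$, Poisson summation gives

$$\sum_{x\in\mathbb Z^2}\overline{T_ef}\;T_{e'}f'=\int\overline{T_ef}\;T_{e'}f'\,d^2x+O(e^{-c/\alpha}).\tag{4}$$

Indeed, for a reciprocal vector $G\ne0$, the operator $T_{-e}e^{iG\cdot x}T_{e'}$ is a guiding-centre unitary times a displacement of the cyclotron oscillator. The vacuum amplitude of this displacement is at most $e^{-c|G|^2/\alpha}$.

Thus $S^\dagger S=1+O(e^{-c/\alpha})$, and we rescale $S$ to have norm one. Put $\Pi=SS^\dagger$ and $Q=1-\Pi$. Then $|\Pi(x,y)|\le2\alpha e^{-\pi\alpha|x-y|^2/2}$, and $\Pi$ is exponentially close to the projector $P$ onto the range of $S$.

**Lemma 1.** We have $\mu_c=-4e^{-\pi\alpha/2}+O(\alpha^3)$, and

$$S^\dagger KS\le C\alpha^3,\qquad QhQ+\alpha Q\le C(K+\alpha^3).\tag{5}$$

*Proof.* In the continuum, $T_e$ sends $F$ to $e^{-|z_e|^2/2}\sum_jz_e^j(\partial_z-\bar z)^jF/j!$. The function $(\partial_z-\bar z)^jF$ lies in Landau level $j$ and has norm $\sqrt{j!}\,\|F\|$. Summing over the four directions leaves only $j=0,4,8,\dots$. With $\lambda=4-4e^{-\pi\alpha/2}\le B$, Eq. (4) therefore gives

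$$\|P(h-\lambda)P\|\le Ce^{-c/\alpha},\qquad\|(h-\lambda)P\|\le C\alpha^2.$$

Next we show $P^\perp hP^\perp\ge2BP^\perp$. Suppose $Pf=0$, $\|f\|=1$ and $\langle f,hf\rangle\le2B$. Interpolate by

$$\tilde f(y)=\sum_x\tau(y-x)e^{i\pi\alpha x\wedge y}f(x),\qquad\tau(e)=(1-|e_1|)_+(1-|e_2|)_+.$$

After a magnetic translation of any plaquette to the origin, this is bilinear interpolation up to phases $1+O(\alpha)$. Hence $\|\tilde f\|\ge1-C\sqrt\alpha$ and $\|(\nabla-iA)\tilde f\|\le\sqrt{2B}+C\alpha$, where $A$ is the vector potential.

For a normalized LLL function $f'$,

$$\langle f',\tilde f\rangle=\int\tau(e)\langle T_ef'-f',f\rangle_{\ell^2}\,d^2e=O(\sqrt\alpha)$$

by Eq. (4). The next Landau level lies at $3B$, so $\|(\nabla-iA)\tilde f\|^2\ge3B(1-C\sqrt\alpha)$. This is a contradiction.

The Cauchy-Schwarz inequality for the off-diagonal block now gives $h-\lambda\ge\frac14P^\perp(h+B)P^\perp-C\alpha^3$. All three statements follow. ∎

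### B. Removal of atoms

We use localization in Fock space [16]. Given a one-body contraction $T$, second-quantize the isometry $f\mapsto Tf\oplus(1-T^\dagger T)^{1/2}f$ and trace out the second component. This maps $\omega$ to a state $\omega_T$, whose $j$-body density matrices are those of $\omega$ conjugated by $T^{\otimes j}$. If $T$ is a function $0\le\chi\le1$, an atom at $x$ is kept with probability $\chi(x)^2$. The hard-core constraint is preserved.

If $\sum_s\chi_s^2=1$, then

$$\sum_s\mathcal E[\omega_{\chi_s}]\le\mathcal E[\omega]+\sum_{s,x,\,|e|=1}|\chi_s(x+e)-\chi_s(x)|^2\langle n_x\rangle_\omega.\tag{6}$$

This holds because each hopping term is multiplied by $1-\frac12\sum_s|\chi_s(x+e)-\chi_s(x)|^2$, and each interaction term by $\sum_s\chi_s^4\le1$.

The *cutoff* of a disc will mean $\chi=\sin\theta$, where $\theta$ falls linearly from $\pi/2$ to $0$ across the outermost layer of width $\ell$. The *rim* consists of the sites within $2\ell$ of the boundary circle.

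Let $\omega$ be a state on $\Lambda$. Let $\sigma$ be a state commuting with the atom number and supported on sites of $\Lambda$ where $\chi=1$. Then $\omega_{\cos\theta}\otimes\sigma$ is a trial state, so its energy is at least $E_0$. With Eq. (6) this gives

$$\langle H\rangle_{\omega_\chi}\le\langle H-E_0\rangle_\omega+\langle H\rangle_\sigma+C\alpha\langle N_{\rm rim}\rangle_\omega.\tag{7}$$

### C. Compression in the lowest Landau level

On the Fock space over $\mathcal F$, let $a_\zeta$ annihilate the normalized coherent orbital $|\zeta\rangle$ centred at $\zeta$. Let $N$ be the particle number and $L=d\Gamma(z\partial_z)$ the angular momentum. The contact interaction is

$$H_0=\sum_{i<j}P_{ij}=\int a_\zeta^{\dagger2}a_\zeta^2\,d\zeta,$$

where $P_{ij}$ projects onto zero relative angular momentum.

**Lemma 2.** There is $m_0>0$ such that, for every $k\ge1$,

$$H_0\ge m_0\,(N-L/k-k/4-1).\tag{8}$$

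The proof adapts ideas of Refs. [13,14] and is given in full in the Appendix.

### D. Local density of the ground state

To transfer Eq. (8) to the lattice we must exclude large clusters of atoms. Put $Y_y=\sum_xe^{-|x-y|/\ell}n_x$.

**Lemma 3.** There is $M=C/g$ such that, for all $y$,

$$\langle Y_y\rangle_\psi\le M,\qquad\langle Y_y^2\,\mathbf 1(Y_y>M)\rangle_\psi\le\alpha^{10}.\tag{9}$$

*Proof.* The effective resistance between any two sites of an $r\times r$ grid is at most $C\ln 2r$ [17]. Applying this to $|f|$ gives, for any two sites $x,y$ of such a square,

$$|f(x)|^2\le2|f(y)|^2+C\ln(2r)\sum_{\text{bonds of the square}}|f-T_ef|^2.\tag{10}$$

We first use the cell method [18]. Let $\mathcal Q$ be a square whose side is a power of two between $5\ell$ and $10\ell$. Drop the bonds leaving it, and suppose it holds $n\ge2$ atoms.

If $n\le2|\mathcal Q|$, divide it into equal square cells, between $n/8$ and $n/2$ in number, and drop the bonds between cells. At least $n/2$ atoms share their cell with another. Order the atoms of each such cell cyclically, and give each atom its kinetic energy and half its interaction with the next one. By Eq. (10) summed over $x$, each contributes at least $cg/r^2\ge c\Delta n$, where $r$ is the cell side.

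If $n>2|\mathcal Q|$, the interaction alone is at least $Un^2/(4|\mathcal Q|)$. In both cases,

$$d\Gamma(h)+W\ge c\Delta N_{\mathcal Q}(N_{\mathcal Q}-1).\tag{11}$$

Now take $p=\lceil6\ln\alpha^{-1}\rceil$ and

$$X_y=p+\sum_x\min\{1,(2-|x-y|/\ell)_+\}\,n_x.$$

One hop changes $X_y$ by at most $1/\ell$. Since $X_y\ge p$, it changes $X_y^p$ by at most $CX_y^p/\ell$. Therefore

$$\langle X_y^p(H-E_0)X_y^p\rangle_\psi=\tfrac12\langle[X_y^p,[H,X_y^p]]\rangle_\psi\le C\alpha\langle X_y^{2p}N'\rangle_\psi,$$

where $N'$ counts the atoms within $14\ell$ of $y$.

Apply Eq. (7) to the state $X_y^p\psi$, with $\sigma$ the vacuum and a disc of radius $12\ell$ about $y$. Bound its left side by Eq. (11), with $\mathcal Q$ centred near $y$, using $K\ge h-C\alpha$ and $m_x\le\alpha$. The result is

$$\langle X_y^{2p}(X_y-p)^2\rangle_\psi\le(C/g)\langle X_y^{2p}N'\rangle_\psi.$$

The number $N'$ is bounded by a sum of $C$ variables $X_{y'}$. For $Z=\max_y\langle X_y^{2p+2}\rangle^{1/(2p+2)}$, Hölder's inequality thus gives $Z^2\le2p^2+CZ/g$. Hence $Z\le C/g$. By Minkowski's inequality, $\langle Y_y^{2p+2}\rangle^{1/(2p+2)}\le M/e$ for a suitable $M=C/g$. The second expectation in Eq. (9) is then at most $M^2e^{-2p}\le\alpha^{10}$. ∎

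### E. Mixing with higher bands

The next lemma shows that the lattice energy controls the contact energy of the LLL component, even at $U=\infty$.

**Lemma 4.** Let $0\le\chi\le1$ be supported in a disc of radius $d\ge\ell$ about a site $s$. Put $\omega=\psi_\chi$ and

$$\mathcal R=\Delta^{-1}\big(\mathcal E[\omega]+\alpha^3\langle N\rangle_\omega\big)+\alpha^{10}d^2.$$

Then $\langle H_0\rangle\le C\mathcal R$ in the LLL state $\omega_{S^\dagger}$, and

$$\sum_x\Big(1-\frac{|x-s|^2}{d^2}\Big)\langle n_x\rangle_\omega\le\frac{\pi\alpha d^2}4+1+C\mathcal R.\tag{12}$$

*Proof.* By a magnetic translation, take $s=0$. The state $\omega$ is a mixture of wave functions $\phi(x_1,x_2,X)$, where $X=(x_3,\dots,x_N)$. We estimate each of them and average at the end.

Put $v_X(y)=(\Pi_1\Pi_2\phi)(y,y,X)$. This is a sampled LLL function at flux $2\alpha$. Equation (4) at that flux gives

$$\langle H_0\rangle\le\frac C\alpha I,\qquad I=N(N-1)\sum_{X,y}|v_X(y)|^2.$$

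Let $r=c_1(\alpha M)^{-1/2}$ with a small constant $c_1$, so that $1\ll r\le\ell$. For fixed $X$, call $y$ *dense* if $Y_y(X)>M$. Call it *crowded* if it is not dense but lies within distance $r$ of a point of $X$. Otherwise call it *free*.

*Crowded sites.* By the Schur test, the operator $\Pi$ at flux $2\alpha$, compressed to the crowded sites, has norm at most $C\alpha r^2M=Cc_1^2$. For small $c_1$ these sites carry at most half of $\|v_X\|^2$. It therefore suffices to bound the other two classes.

*Dense sites.* The Gaussian bound on $\Pi$ and the Cauchy-Schwarz inequality give

$$|v_X(y)|^2\le C\alpha^2\sum_{x_1,x_2}e^{-2|x_1-y|/\ell-|x_2-y|/\ell}|\phi(x_1,x_2,X)|^2.$$

The contribution of these sites to $I$ is thus at most

$$C\alpha^2\sum_ye^{-(|y|-d)_+/\ell}\langle Y_y^2\mathbf 1(Y_y>M)\rangle_\phi.$$

Removing atoms only decreases $Y_y$. After averaging, Lemma 3 bounds this contribution by $C\alpha^{12}d^2$.

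*Free sites.* Write $\Pi_1\Pi_2=1-Q_1-\Pi_1Q_2$ and estimate the three terms separately. The first contributes $2\langle W\rangle/U$, or zero for hard-core bosons.

By symmetry, the second contributes at most

$$N\sum_{x_2,\dots,x_N}\ \sum_{j\ \rm isolated}|(Q_1\phi)(x_j,x_2,\dots,x_N)|^2,$$

where $x_j$ is isolated if no other point of $x_2,\dots,x_N$ lies within distance $r$. The isolated points lie in disjoint squares of side $\lfloor r/2\rfloor$. Apply Eq. (10) in each square with $x=x_j$, averaged over $y$. This gives the bound

$$C\big\langle d\Gamma(\ln\alpha^{-1}\,QhQ+r^{-2}Q^2)\big\rangle.$$

For the third term,

$$|(\Pi_1Q_2\phi)(y,y,X)|^2\le C\alpha\sum_{x_1}e^{-|x_1-y|/\ell}|(Q_2\phi)(x_1,y,X)|^2.$$

On free sites $Y_y(x_1,X)\le M+1$. Symmetrizing over the $N-1$ variables $(x_1,X)$ bounds this contribution by $C\alpha M\langle d\Gamma(Q^2)\rangle$.

Since $M=C/g$ and $Q^2\le Q$, Lemma 1 bounds the three terms together by $(C/g)(\mathcal E+\alpha^3\langle N\rangle)$. This proves $\langle H_0\rangle\le C\mathcal R$.

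Finally, apply Eq. (8) to $\omega_{S^\dagger}$ with $k=\pi\alpha d^2$. The identity $\partial_zS^\dagger=S^\dagger\bar z_x$ gives $S\,z\partial_z\,S^\dagger\le\pi\alpha|x|^2$. Hence

$$S(1-z\partial_z/k)S^\dagger\ge1-|x|^2/d^2-Q.$$

Lemma 1 gives $\langle d\Gamma(Q)\rangle_\omega\le C\mathcal R$, and Eq. (12) follows. ∎

## III. Results and discussions

The homogeneous and trapped systems are both covered by one local statement.

**Theorem.** There are absolute constants $\alpha_0,c_0,\delta_0,C>0$ with the following property. Let $0<\alpha\le\alpha_0$ and $\sqrt\alpha\le U\le\infty$. Let $\psi$ be a ground state of Eq. (1), with $m_x\le\alpha$ on $\Lambda$. Let $D\subset\Lambda$ be a lattice disc of radius $R$ on which

$$0<m_-\le m_x\le m_+\le c_0\Delta,$$

and suppose that

$$\delta:=\frac{\alpha^2+\sqrt{\ell/R}}g+\frac{m_+-m_-}\Delta\le\delta_0.$$

Then the filling factor $\nu_D=\langle N_D\rangle_\psi/(\pi\alpha R^2)$ satisfies

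$$-C\delta\,\frac\Delta{m_+}\le\nu_D-\frac12\le C\delta.\tag{13}$$

*Proof.* Centre $D$ at the origin and let $\chi$ be its cutoff. Write

$$\omega=\psi_\chi,\qquad\mathcal E=\mathcal E[\omega],\qquad\bar N=\langle N\rangle_\omega,\qquad N_0=\pi\alpha R^2/2.$$

The intermediate length $d=\sqrt{\ell R}/g$ satisfies $d/R\le\delta$ and $\ell/(gd)\le\delta$. Lemma 3 gives $\langle N_{\rm rim}\rangle_\psi\le CR/(g\ell)\le Cg\delta N_0$. It therefore suffices to estimate $\bar N$.

*Step 1: a trial state.* Restrict the Laughlin function $\prod_{i<j}(z_i-z_j)^2$ of $N_L=\lfloor\pi\alpha(R-d)^2/2\rfloor$ atoms to the lattice. It has no double occupancy, and its kinetic energy is at most $C\alpha^3N_L$ by Lemma 1.

Its degree in each variable is below $2N_L$. Polynomials of such degree obey $\|z^jF\|^2\le(2N_L+j)^j\|F\|^2$. Taking $j=\lfloor\alpha Rd\rfloor$, the probability that a given atom lies beyond $R-4\ell$ is at most

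$$2\Big(\frac{2N_L+j}{\pi\alpha(R-4\ell)^2}\Big)^j\le2(1-d/R)^j\le Ce^{-\alpha d^2}\le Cg\delta.$$

Apply the cutoff of the disc of radius $R-\ell$. By Eq. (6), the resulting state $\sigma$ satisfies

$$\langle H\rangle_\sigma\le-m_-N_0+C\delta\Delta N_0.\tag{14}$$

Equation (7), applied to $\psi$, now gives

$$\mathcal E\le m_+(\bar N-N_0)+C\delta\Delta N_0.\tag{15}$$

*Step 2: the cost of excess atoms.* Let $\xi_s$ be the cutoff of the disc of radius $d$ about $s$. Apply Eq. (12) to $\omega_{\xi_s}=\psi_{\chi\xi_s}$ and sum over all sites $|s|\le R+d$. The left sides add up to $\frac12\pi d^2(1+O(\ell/d))\bar N$. The number of terms is $\pi R^2(1+O(\delta))$.

To sum the energies, group the centres into cosets of $\lceil4d\rceil\mathbb Z^2$. Within a coset the discs are disjoint, so Eq. (6) applies after adding one complementary function. Each site lies in at most $Cd\ell$ rims. Hence

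$$\sum_s\mathcal E[\omega_{\xi_s}]\le Cd^2\mathcal E+C\alpha d\ell\bar N,\qquad\sum_s\langle N\rangle_{\omega_{\xi_s}}\le Cd^2\bar N.$$

Dividing the summed inequality by the coefficient of $\bar N$ on its left, we obtain

$$\bar N\le(1+C\delta)N_0+\frac{C\mathcal E}\Delta+C\Big(\frac{\alpha^2}g+\frac\ell{gd}\Big)\bar N.$$

For small $\delta_0$ the last term can be absorbed. Thus, with an absolute constant $C_1\ge1$,

$$\bar N-N_0\le C_1\mathcal E/\Delta+C\delta N_0.\tag{16}$$

*Step 3: conclusion.* Take $c_0=1/(2C_1)$. Inserting Eq. (16) in Eq. (15) gives $\mathcal E\le C\delta\Delta N_0$. Equation (16) then gives the upper bound in Eq. (13). The lower bound follows from Eq. (15) and $\mathcal E\ge0$. ∎

### A. Homogeneous system

Take $\varepsilon=0$, $m=\mu-\mu_c$ and $\Lambda=D$. Let $R\to\infty$ at fixed $\alpha$, and let $\rho$ be any limit point of the density.

#### 1. The plateau

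For $0<m\le c_0\Delta$, the theorem gives

$$-\frac{C\alpha^3}m\le\frac\rho\alpha-\frac12\le\frac{C\alpha^2}g.\tag{17}$$

The same holds in large square boxes, by averaging Eq. (13) over discs and using Lemma 3 near the walls. In particular, $\nu=1/2+O(\alpha^2/g)$ throughout the window

$$c_0\Delta/4\le m\le c_0\Delta.\tag{18}$$

For hard-core bosons, particle-hole exchange combined with complex conjugation sends $(\mu,\rho)$ to $(-\mu,1-\rho)$. There is thus a second plateau at $\rho=1-\alpha/2$.

The ground state also has Laughlin correlations. From $E_0\le\langle H\rangle_\sigma$ and Eqs. (14) and (17),

$$\limsup_{R\to\infty}\mathcal E[\psi]/N_0\le C\alpha^3.\tag{19}$$

In the window (18), Lemma 1 then shows that the fraction of atoms outside the sampled LLL is $O(\alpha^2)$. By Lemma 4, the LLL component has only $O(\alpha^2/g)$ pairs of zero relative angular momentum per atom.

#### 2. Středa slope

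Cold-atom experiments infer the Hall conductance from the change of density with flux [2,19]. Fix $U$, choose $\mu$ so that $m=3c_0\Delta/4$, and put $\alpha'=\alpha+c_0\Delta/20$. By Lemma 1, this change of flux raises $\mu_c$ by $(\pi/10+o(1))c_0\Delta$. The same $\mu$ therefore lies in the window (18) at both fluxes, and Eq. (17) gives

$$\frac{\rho(\alpha',\mu)-\rho(\alpha,\mu)}{\alpha'-\alpha}=\frac12+O\Big(\frac{\alpha^2}{g^2}\Big).\tag{20}$$

This distinguishes the plateau from an insulator commensurate with the lattice, for which the slope is zero.

#### 3. Width of the plateau

The scale $\Delta$ is optimal: there is a constant $C_2$ such that $\rho\ge3\alpha/4$ whenever $m\ge C_2\Delta$.

To see this, let $P'$ project onto the polynomials of degree below $2N_L$. Take the gauge-invariant quasi-free state with one-body density matrix $SP'S^\dagger$. It has about $2N_0$ atoms and kinetic energy at most $C\alpha^3N_0$. Wick's theorem gives $\langle b_x^\dagger b_y^\dagger b_yb_x\rangle\le C\alpha\langle n_x\rangle$. If $U\le1/\ln\alpha^{-1}$, the interaction energy is already at most $C\Delta N_0$.

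For larger $U$, attach to atom $i$ the spinor $(\cos\theta_i,\sin\theta_i)$, where

$$\theta_i=\max_{j\ne i}\vartheta(x_i-x_j),\qquad\vartheta(x)=\frac\pi2\Big[1-\frac{4\ln(1+|x|)}{\ln\alpha^{-1}}\Big]_+.$$

Trace out the atoms in the second component. This removes all double occupancy and only a fraction $O(\sqrt\alpha)$ of the atoms. As in Eq. (6), the kinetic energy rises by at most $C\alpha N_0\sum_x|\nabla\vartheta|^2\le C\Delta N_0$.

In either case, the spatial cutoff of Step 1 leaves a state with at least $1.8N_0$ atoms and $\mathcal E\le C\Delta N_0$. Hence $-m\langle N\rangle_\psi\le E_0\le-1.8mN_0+C\Delta N_0$, which proves the claim.

### B. Inhomogeneous system

Suppose the slope of the envelope is at most $F$ in the region where $m_x\ge0$. Choosing $R=\ell(\alpha/F\ell)^{2/3}$ gives

$$\delta\le\big[\alpha^2+3(F\ell/\alpha)^{1/3}\big]/g.\tag{21}$$

When this is below $\delta_0$, every disc of radius $R$ on which $m_x$ lies in the window (18) has $\nu_D=1/2+O(\delta)$.

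For the harmonic trap $\varepsilon_x=\Omega|x|^2$ with $3c_0\Delta/4\le\mu-\mu_c\le\alpha$, we may take $F=2\sqrt{\Omega\alpha}$. For $\Omega\le c\alpha^2g^6$ and a sufficiently large lattice, it follows that

$$\Big|\nu_D-\frac12\Big|\le\frac Cg\Big[\alpha^2+\Big(\frac\Omega{\alpha^2}\Big)^{1/6}\Big]\tag{22}$$

for all such discs centred where $c_0\Delta/2\le m_x\le3c_0\Delta/4$. For $\mu-\mu_c=3c_0\Delta/4$ this region is the core of the cloud, and for larger $\mu$ it is a ring. Its area is proportional to $\Delta/\Omega$, so it holds arbitrarily many atoms as the trap is weakened.

Reference [6] attributed the absence of QH states in a harmonic trap to the growth of the slope with distance. Equation (22) shows that at small flux this growth is no obstruction. Likewise, a Gaussian envelope of depth $U_0$ and waist $w$ has $F\le CU_0/w$. Any depth is therefore allowed if the waist is large enough.

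### C. Condensate fraction

The Penrose-Onsager criterion identifies a SF state through $p_m$, the largest eigenvalue of the one-body density matrix divided by the atom number. We bound it in the homogeneous hard-core system.

Let $\varphi$ be a normalized orbital, $A=\sum_x\bar\varphi(x)b_x$ and $n_\varphi=\|A\psi\|^2$. The hard-core commutation relations give

$$[b_x,H]=(1-2n_x)(Kb)_x-mb_x.$$

Here $1-2n_x$ is unitary, and $\sum_x\|(Kb)_x\psi\|^2\le8\mathcal E[\psi]$ because $0\le K\le8$. Consequently,

$$mn_\varphi-\sqrt{8n_\varphi\mathcal E[\psi]}\le\langle A^\dagger(H-E_0)A\rangle_\psi\le\langle[A^\dagger,[H,A]]\rangle_\psi\le C.$$

The last step holds because the double commutator couples only equal or neighbouring sites. Thus $n_\varphi\le C/m+8\mathcal E[\psi]/m^2$ for every orbital. In the window (18), Eq. (19) gives

$$\limsup_{R\to\infty}p_m\le C\alpha^3/\Delta^2=C\alpha\ln^2\alpha.\tag{23}$$

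A SF state with a condensate fraction of order one, whether uniform, striped or a vortex lattice, is therefore not the ground state in this window.

## IV. Conclusions

At small flux, the ground state of the nearest-neighbour BHM has filling $1/2+O(\alpha^2/g)$ over a range of chemical potential of the optimal order $\alpha g$. It has Laughlin pair correlations and a Středa slope close to $1/2$. In the hard-core case its condensate fraction vanishes with $\alpha$. The plateau persists in slowly varying envelope potentials, including weak harmonic traps. Exact flatness at fixed flux, other filling factors, and the range $1/5\le\alpha\le1/2$ remain outside the present proof.

## Appendix

Here we prove Lemma 2. Part 1 uses the spectator-oscillator identity and the two families of inequalities with which Seidel and Tang obtain the bosonic gap [13]. We choose explicit weights and keep the four-body remainder local. Parts 2 and 3 adapt the idea, used for fermions in Ref. [14], of removing a pair and then partly emptying its neighbourhood. We write $n_\zeta=a_\zeta^\dagger a_\zeta$.

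### 1. A local gap inequality

Let $\Psi$ be a symmetric $N$-particle polynomial, with $N\ge2$. Put $t=(z_1+z_2)/\sqrt2$ and $u=(z_1-z_2)/\sqrt2$. The vector $\Xi=\binom N2^{1/2}P_{12}\Psi$ is independent of $u$, and $\|\Xi\|^2=\langle\Psi,H_0\Psi\rangle$.

For each spectator $i\ge3$, use the orthonormal coordinates

$$r_i=(\sqrt2z_i-t)/\sqrt3,\qquad Z_i=(z_i+\sqrt2t)/\sqrt3,$$

and let $q_i$ be the degree in $r_i$. The vector $\Xi$ has no component with $q_i=1$, since no nonzero linear function of $(r_i,u)$ is symmetric in the three particles.

Exchanging particles $1$ and $i$ sends $(r_i,u)$ to $\frac12(-r_i+\sqrt3u,\ \sqrt3r_i+u)$. Its diagonal matrix elements $s_j(q)$, in the normalized monomials $r_i^qu^j$, satisfy

$$\sum_qs_j(q)x^q=\frac{(x+1/2)^j}{(1+x/2)^{j+1}}.\tag{A1}$$

In particular $s_0(q)=(-1/2)^q$. Sorting the terms of $H_0^2$ into equal, overlapping and disjoint pairs gives

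$$\|H_0\Psi\|^2=\Big\langle\Xi,\Big[1+2\sum_is_0(q_i)+V\Big]\Xi\Big\rangle,\tag{A2}$$

where $V=\sum_{3\le i<i'}P_{ii'}$.

The symmetrizer of particle $1$ with the spectators is positive. Its expectation in $\Xi u^j/\sqrt{j!}$ gives the first family of inequalities,

$$1+\sum_is_j(q_i)\ge0\qquad(j\ge0).\tag{A3}$$

For the second inequality, let $\Xi_\zeta$ be the spectator vector obtained by projecting $t$ onto the oscillator state of degree nine, displaced by $\sqrt2\zeta$. These displaced states resolve the identity with the measure $2d\zeta$. Integrating $n_\zeta\le1+\binom{n_\zeta}2$ gives

$$\sum_i\langle\Xi,\beta_{q_i}\Xi\rangle\le\|\Xi\|^2+\mathcal V,\qquad\mathcal V=2\int\Big\langle\Xi_\zeta,\binom{n_\zeta}2\Xi_\zeta\Big\rangle d\zeta,\tag{A4}$$

where $\beta_q=\frac23\binom9q2^{9-q}/3^9$. The binomial weights come from $t=(\sqrt2Z_i-r_i)/\sqrt3$. The factor $2/3$ arises because the joint displacement shifts $Z_i$ by $\sqrt3\zeta$ and leaves $r_i$ fixed.

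We combine the inequalities (A3) with the weights

$$w_j=2\delta_{j0}+2^{-j}\,\frac{(j-1)(j-7)(j-8)(j+8)}{224}\ge0.$$

The quartic in the numerator equals $\sum_lc_l\binom jl$, with

$$(c_0,\dots,c_4)=(-448,\,448,\,-148,\,-12,\,24).$$

Since $\sum_j2^{-j}\binom jl=2$, we have $\sum_jw_j=11/14$. Equation (A1) gives

$$\sum_{j,q}2^{-j}\binom jls_j(q)x^q=\frac43\Big(\frac{1+2x}3\Big)^l.$$

It follows that $\sum_jw_js_j(q)=2s_0(q)+e_q$, where $e_q=0$ for $q>4$ and

$$(e_0,\dots,e_4)=\tfrac1{567}(-1064,\,785,\,-216,\,20,\,16).$$

For $v=81/392$ we have $v\beta_3=64/1701>e_3$ and $v\beta_4=e_4$. So $e_q\le v\beta_q$ for every $q\ne1$. Equations (A2)–(A4) now give

$$\|H_0\Psi\|^2\ge\gamma\|\Xi\|^2+\langle\Xi,V\Xi\rangle-v\mathcal V,\qquad\gamma=1-\tfrac{11}{14}-v=\tfrac3{392}.\tag{A5}$$

### 2. Emptying a neighbourhood

Let $\eta$ be small, and put $m_0=\eta^4$ and $\mathcal K=H_0+m_0(L/k-N)$.

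The number of particles in any finite set of monomial orbitals is bounded by a multiple of $\int_{|\zeta|\le1}n_\zeta\,d\zeta$. It is hence bounded by an arbitrarily small multiple of $H_0$ plus a constant. The occupation of orbitals of degree at least $4k$ is at most $L/4k$. So $\mathcal K\ge m_0(N+L/2k)-\text{const}$, and $\mathcal K$ has a lowest eigenvalue $G_0$.

We claim that, for every centre $\zeta_0$,

$$\mathcal K\ge G_0+(1-C\eta^2)\binom{n_{\zeta_0}}2-C\eta^2,\tag{A6}$$

with $C$ independent of $k$. To prove this, define

$$\varphi(\zeta)=e^{1-\sqrt{1+\eta^2|\zeta-\zeta_0|^2}},\qquad\Phi=\int\varphi(\zeta)|\zeta\rangle\langle\zeta|\,d\zeta,\qquad T=1-\Phi.$$

Then $|\nabla\varphi|\le\eta\varphi$, $|\nabla^2\varphi|\le C\eta^2\varphi$ and $\int\varphi\le C\eta^{-2}$. We compare $\langle\mathcal K\rangle$ in a state $\omega$ and in $\omega_T$. Put $\mathcal C(\zeta)=\langle a_\zeta^{\dagger2}a_\zeta^2\rangle_\omega$.

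Passing to $\omega_T$ replaces $a_\zeta$ by $\tilde a_\zeta=a_\zeta-\int\varphi(\xi)\langle\zeta|\xi\rangle a_\xi\,d\xi$. Taylor expansion of $\varphi$ about $\zeta$ gives

$$\tilde a_\zeta^2=(1-\varphi)^2a_\zeta^2+O(\eta\varphi)\,a_\zeta a'_\zeta+\eta^2\varphi\iint\kappa(\xi,\xi')a_\xi a_{\xi'}\,d\xi\,d\xi'.$$

Here $\varphi=\varphi(\zeta)$, the operator $a'_\zeta$ annihilates the first excited orbital about $\zeta$, and $|\kappa|\le Ce^{-(|\xi-\zeta|^2+|\xi'-\zeta|^2)/4}$.

The operator $a_\zeta a'_\zeta$ annihilates a pair of zero relative angular momentum. It is therefore an integral of $a_\xi^2$ against a kernel with Gaussian decay. For the last term, normal ordering and $n^2\le1+2n(n-1)$ give

$$\langle a_{\xi'}^\dagger a_\xi^\dagger a_\xi a_{\xi'}\rangle\le\langle n_\xi^2+n_{\xi'}^2\rangle\le2+2\mathcal C(\xi)+2\mathcal C(\xi').$$

Use the convexity bound $\|(1-\varphi)^2X+Y\|^2\le(1-\varphi)\|X\|^2+\|Y\|^2/\varphi$ and integrate over $\zeta$. Since $\varphi(\zeta)\le e^{\eta|\zeta-\xi|}\varphi(\xi)$, we obtain

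$$\langle H_0\rangle_{\omega_T}\le\langle H_0\rangle_\omega-(1-C\eta^2)\int\varphi\,\mathcal C+C\eta^2.$$

For the one-body terms, $1-2\Phi\le T^2\le1-\Phi$. The commutator $[\partial_z,\Phi]$ has the same form as $\Phi$, with $\partial\varphi$ in place of $\varphi$. Thus

$$|\langle F,[\partial_z,\Phi]F'\rangle|^2\le\eta^2\langle F,\Phi F\rangle\langle F',\Phi F'\rangle.$$

Expanding $\|\partial_zTF\|^2$ then gives $T\,z\partial_z\,T\le z\partial_z+2\eta^2\Phi$. The one-body part of $\mathcal K$ consequently rises by at most

$$4m_0\langle d\Gamma(\Phi)\rangle_\omega\le4\eta^4\int\varphi\,(1+\mathcal C).$$

Finally, $\varphi$ is radial about $\zeta_0$. So $\int\varphi\,a_\zeta^{\dagger2}a_\zeta^2\,d\zeta$ is a positive sum over the angular momenta of the pair about $\zeta_0$. Its lowest term is $\binom{n_{\zeta_0}}2$, with coefficient $2\int\varphi\,e^{-2|\zeta-\zeta_0|^2}d\zeta\ge1-C\eta^2$. Together with $\langle\mathcal K\rangle_{\omega_T}\ge G_0$, these estimates prove Eq. (A6).

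### 3. Proof of Lemma 2

Choose a normalized ground state $\Psi$ of $\mathcal K$ that is also an eigenvector of the commuting operators $N$, $L$ and $H_0$. Write $H_0\Psi=E\Psi$. We show that $E=0$, which is immediate if $N<2$.

Removing a pair lowers $N$ by two and cannot raise $L$. Since $\|\Xi\|^2=E$,

$$2\int\langle\Xi_\zeta,\mathcal K\,\Xi_\zeta\rangle\,d\zeta\le\langle\Xi,V\Xi\rangle+(G_0-E+2m_0)E.$$

For small $\eta$, Eq. (A6) with $\zeta_0=\zeta$ bounds the left side below by $(G_0-C\eta^2)E+v\mathcal V$. Hence

$$\langle\Xi,V\Xi\rangle-v\mathcal V\ge E^2-C\eta^2E.$$

Comparison with Eq. (A5) gives $(\gamma-C\eta^2)E\le0$. Fixing $\eta$ small enough forces $E=0$.

The polynomial $\Psi$ is therefore divisible by $\prod_{i<j}(z_i-z_j)^2$, so $L\ge N(N-1)$. It follows that

$$G_0\ge m_0\min_N\Big[\frac{N(N-1)}k-N\Big]\ge-m_0\frac{(k+1)^2}{4k}\ge-m_0\Big(\frac k4+1\Big),$$

which is Eq. (8). ∎
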